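\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\im}{\operatorname{im}}

\begin{document}
\title{\textbf{Formal exactness, relations and linear division for matrices
of smooth functions.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ and $B$ be matrices of smooth functions such that $AB=0$. We prove that
if this complex is exact on formal power series at one point, then it is exact
on smooth functions near that point. We assume no analyticity, no genericity and
no \L ojasiewicz inequality, so this extends the flatness theorem of Malgrange to
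arbitrary smooth coefficients. We deduce that every smooth matrix with closed
range has locally a finite free resolution, which is an analogue of Oka's
coherence theorem. We also deduce that it has a continuous linear right inverse
on its range, as Bierstone and Schwarz proved for analytic matrices. Finally, we
obtain the de Rham--Saito division lemma for smooth forms under a purely formal
hypothesis.
\end{abstract}

\tableofcontents

\section*{Introduction.}

Consider on $\R^3$ the two functions
\begin{equation}\label{example}
f=x_2^2+e^{-1/x_1^2},\qquad g=x_3^2+e^{-1/x_1^2},
\end{equation}
and let $u,v$ be smooth functions such that $gu=fv$. The origin is the only
common zero of $f$ and $g$, hence $h=u/f=v/g$ is a well defined smooth function on
$\R^3\setminus\{0\}$. We would like to know whether $h$ is smooth at the origin.

The usual way to control such a quotient is a \L ojasiewicz inequality, which
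bounds its growth by a negative power of the distance to the zero set. There is
no such inequality here, since the restrictions of $f$ and $g$ to the $x_1$ axis
are flat at $0$. The ideal $(f,g)$ is not even closed. Indeed,
$e^{-1/(2x_1^2)}$ lies in its closure by Whitney's spectral theorem, and by
restricting to the same axis we see that it does not lie in the ideal.

For Taylor series, on the other hand, the question is trivial: $f$ and $g$ become
$x_2^2$ and $x_3^2$, which are \textbf{coprime}. We shall see that this fact alone
forces $h$ to be smooth, and that it is an instance of a general principle.

\textbf{Throughout, $M$ is a smooth second countable manifold of dimension $n$,
and spaces of smooth sections carry their usual Fr\'echet topology.}
Let $A:E_1\to E_0$ be a morphism of smooth real vector bundles of finite rank
over $M$. Locally, $A$ is a matrix of smooth functions. We write $\ker A$ and
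$\im A$ for its kernel and its range on smooth sections, and we call the elements
of $\ker A$ \emph{relations}. We study three problems:
\begin{enumerate}
\item can one decide on Taylor series at a single point that a given family of
relations generates all the relations near that point,
\item if $\im A$ is closed, is the module of relations locally finitely generated,
\item if $\im A$ is closed, can one solve $Au=h$ by a continuous linear operator
$h\mapsto u$.
\end{enumerate}
For analytic coefficients the three answers are positive, by theorems of Oka,
Malgrange and Bierstone--Schwarz. For smooth coefficients they were known, as far
as we are aware, only under additional hypotheses which we recall below. We give
a positive answer to all three in general.

\paragraph{Complexes which are formally exact at a point.}
In a chart and in local frames, we denote by $\hat A_x$ the Taylor series of $A$ at
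$x$. It is a matrix over $\R[[y]]$, where $y=(y_1,\dots,y_n)$.

\begin{defi}
A complex on $M$ is a pair of morphisms
$E_2\xrightarrow{B}E_1\xrightarrow{A}E_0$ such that $AB=0$. It is formally exact
at $x$ if $\ker\hat A_x=\im\hat B_x$ over $\R[[y]]$.
\end{defi}

This does not depend on the chart or on the frames. Our main result is
\begin{thm}\label{mainthm}
Let $(A,B)$ be a complex on $M$.
\begin{enumerate}
\item The set $U$ of points where it is formally exact is open.
\item Over every open subset of $U$, we have $\ker A=\im B$ on smooth sections.
In particular $B$ has closed range there.
\end{enumerate}
\end{thm}

The example (\ref{example}) is the case $A=(g,-f)$, $B={}^t(f,g)$. It shows that the
range of $A$ need not be closed in Theorem \ref{mainthm}. When it is closed, we
obtain the answer to the last two problems.

\begin{thm}\label{closedthm}
For a morphism $A:E_1\to E_0$, the following are equivalent:
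\begin{enumerate}
\item $\im A$ is closed in $C^\infty(M,E_0)$,
\item there is a continuous linear map $\sigma:\im A\to C^\infty(M,E_1)$ such that
$A\sigma=\Id$.
\end{enumerate}
If they hold, then every point has a neighborhood on which there is a complex of
vector bundles
\begin{equation}\label{resolution}
0\longrightarrow E_N\xrightarrow{B_N}\cdots\xrightarrow{B_3}E_2
\xrightarrow{B_2}E_1\xrightarrow{A}E_0,\qquad N=\max(n,2),
\end{equation}
which is exact on smooth sections over every open subset. If moreover $M$ is
compact, $\ker A$ is a finitely generated $C^\infty(M)$-module.
\end{thm}

\textbf{Remark}: Some hypothesis on $A$ is necessary. If $A$ is the function on
$\R$ equal to $e^{-1/x}$ for $x>0$ and to $0$ for $x\leqslant 0$, the module $\mathcal K$
of germs of relations at $0$ satisfies $\mathcal K=x\mathcal K\neq0$, so it is not
finitely generated. Also, Theorem \ref{closedthm} cannot be reduced to the analytic
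case by a change of coordinates. For instance $x_2(x_2-e^{-1/x_1^2})$ generates a
closed ideal, as each factor does, and its zero set consists of two curves with
a contact of infinite order.

In the first section we deduce Theorem \ref{mainthm} from a statement on continuous
families of complexes of formal power series (Proposition \ref{families}). This
statement is proved in the second section by an induction on valuation rings. The
third section contains the proof of Theorem \ref{closedthm}. In the last one we give
applications to flatness, to the division of forms and to closed modules. Our
argument uses an ultrafilter and gives no explicit bound on the loss of
derivatives.

\paragraph{Related works.}
After the solution of the division problem by H\"ormander \cite{Hormander} and
\L ojasiewicz \cite{Lojasiewicz}, Malgrange \cite[Chapter VI]{Malgrange} proved that
analytic matrices have closed range and that smooth germs are flat over analytic
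germs. The latter result is Theorem \ref{mainthm} for analytic $A$ and $B$. Tougeron
and Merrien \cite{TM} extended it to inverse images of analytic modules by smooth
maps in general position, and Tougeron's book \cite{Tougeron} develops the theory of
closed modules of smooth functions. These proofs use stratifications and
\L ojasiewicz inequalities.

For the complex given by exterior multiplication, exactness on smooth forms was
proved by Moussu \cite{Moussu} when the singularity is algebraically isolated, and by
Jakubczyk \cite{Jakubczyk} under a depth condition in the ring of smooth germs.
Continuous linear division by analytic matrices is due to Bierstone and Schwarz
\cite{BS}. The passage from an exact complex to a linear splitting by means of the
theorem of Vogt and Wagner \cite{VW} is well known, see also \cite{DV,DJ}. What was
missing for a smooth matrix is the exact complex.

Several of our tools are borrowed. Linear systems in $C^m$ were studied with the
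methods of Whitney's extension problem by Fefferman and Luli \cite{FL}, and we use the
finiteness principle of Fefferman, Israel and Luli \cite{FIL}. The variation of
Hironaka's diagram of initial exponents in families was applied to smooth division
by Bierstone and Milman \cite{BM}. Ultrapowers were used to obtain uniform bounds in
commutative algebra by van den Dries and Schmidt \cite{vdDS}. Our Proposition
\ref{valuation} is in the spirit of the finiteness theorems of Raynaud and Gruson
\cite{RG} over valuation rings.

\section{Exactness on smooth functions.}

\subsection{Proof of Theorem \ref{mainthm}.}

\paragraph{Complexes of formal power series.}
For a commutative ring $W$ we set $R_W=W[[y_1,\dots,y_n]]$. We write $\n^j$ for the
set of vectors whose entries have order $\geqslant j$, with no condition if
$j\leqslant0$. A \emph{complex over $W$} is a pair of matrices
\[
R_W^r\xrightarrow{B}R_W^q\xrightarrow{A}R_W^p,\qquad AB=0,
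\]
and it is \emph{exact} if $\ker A=\im B$. A \emph{homotopy with loss $d$} is a pair of
$W$-linear maps $s:R_W^q\to R_W^r$ and $t:R_W^p\to R_W^q$, which send $\n^j$ into
$\n^{j-d}$ for all $j$, and which satisfy
\[
Bs+tA=\Id .
\]
A complex which has a homotopy is exact. For $u\in R_\R^q$, let $|u|_l$ be the largest
absolute value of a coefficient of $u$ of degree $<l$.

The next proposition is the main point of the paper. We take it for granted in
this section and prove it in Section \ref{sectionfamilies}.

\begin{prop}\label{families}
Let $(A_\tau,B_\tau)$ be complexes over $\R$ of fixed size, indexed by a metric space,
such that every coefficient depends continuously on $\tau$. Assume that
$(A_{\tau_0},B_{\tau_0})$ is exact. Then there are integers $d,l$ and a constant $C$
such that for all $\tau$ near $\tau_0$:
\begin{enumerate}
\item $(A_\tau,B_\tau)$ has a homotopy with loss $d$,
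\item for every $u\in\ker A_\tau$ there is $v\in\R^r$ such that
$B_\tau(0)v=u(0)$ and $|v|\leqslant C|u|_l$.
\end{enumerate}
\end{prop}

\paragraph{Reduction to a cube.}
In a chart, the family $x\mapsto(\hat A_x,\hat B_x)$ is continuous. Hence the first claim
of Theorem \ref{mainthm} follows from the first claim of Proposition \ref{families}.

Local solutions of $Bv=u$ can be glued by a partition of unity. For the second claim
we may therefore assume that $A$ and $B$ are matrices defined near a closed cube
$\Pi\subset\R^n$, and that the complex is formally exact at every point of $\Pi$.
Given $u$ smooth near $\Pi$ with $Au=0$, we must find a smooth solution of $Bv=u$ on the
interior $\Omega$ of $\Pi$. By compactness there is an integer $d$ such that
$(\hat A_x,\hat B_x)$ has a homotopy with loss $d$ \textbf{for all} $x\in\Pi$.

\paragraph{Solutions of finite class.}
We use the following finiteness principle.

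\begin{thm}[Fefferman--Israel--Luli \cite{FIL}]\label{finiteness}
Given $m,n,r\geqslant1$, there are $k$ and $C$ with the following property. Let
$X\subset\R^n$ be finite and let $\Gamma(x)\subset\R^r$ be convex for each $x\in X$.
Assume that for every $S\subset X$ with at most $k$ points, some
$v\in C^m(\R^n)^r$ of norm $\leqslant1$ satisfies $v(x)\in\Gamma(x)$ on $S$. Then some
$v\in C^m(\R^n)^r$ of norm $\leqslant C$ satisfies $v(x)\in\Gamma(x)$ on $X$.
\end{thm}

Here the norm is the supremum of the derivatives of order $\leqslant m$.

\begin{lemm}\label{finiteclass}
Let $u$ be smooth near $\Pi$ with $Au=0$. For every $m$, there is $v\in C^m(\R^n)^r$ such
that $Bv=u$ on $\Pi$.
\end{lemm}

\begin{proof}
Let $k$ be given by Theorem \ref{finiteness} for the class $C^{m+1}$. We shall view $k$
points of $\Pi$ as a single point, for a complex of larger size. For
$\tau=(z^1,\dots,z^k)\in\Pi^k$, set
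\[
w_i=\prod_{a=1}^k(x_i-z^a_i),\quad 1\leqslant i\leqslant n,\qquad
S_\tau=\varprojlim_j\ \R[x]/(w_1,\dots,w_n)^j .
\]
The common zeros of the $w_i$ form a finite grid, which lies in $\Pi$ and contains
the points $z^a$. The ring $S_\tau$ has two descriptions. It is the product of the
rings of formal power series at the points of the grid. It is also a free
$\R[[w]]$-module with basis $x^\beta$, $0\leqslant\beta_i<k$.

By the first description, a function $f$ which is smooth near $\Pi$ defines an element
$f_\tau\in S_\tau$, and $f\mapsto f_\tau$ is a ring homomorphism. The coefficients of
$f_\tau$ on the elements $x^\beta w^\gamma$ are \textbf{continuous in $\tau$}, even where
points collide. Indeed, modulo $(w_1^j,\dots,w_n^j)$ the element $f_\tau$ is the tensor
product Hermite interpolation polynomial of $f$. Its coefficients are combinations,
with coefficients polynomial in $\tau$, of iterated divided differences of $f$. These are
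continuous in the nodes by the Hermite--Genocchi integral formula.

Applying this to the functions $x^\beta f$, we see that $A$ and $B$ act on powers of
$S_\tau$ by matrices $A_\tau,B_\tau$ over $\R[[w]]$ which form a continuous family of
complexes. Each of them is exact, by the first description of $S_\tau$. Moreover
$A_\tau u_\tau=0$, and each coefficient of $u_\tau$ is bounded on $\Pi^k$. We apply the second
claim of Proposition \ref{families} and cover $\Pi^k$ by finitely many neighborhoods. This
gives a constant $C$, and for every $\tau$ a polynomial
\[
v_\tau=\sum_{0\leqslant\beta_i<k}v_{\tau,\beta}\,x^\beta,\qquad |v_{\tau,\beta}|\leqslant C,
\]
such that $B_\tau v_\tau\equiv u_\tau$ modulo $(w_1,\dots,w_n)$. In particular
$Bv_\tau=u$ at $z^1,\dots,z^k$.

After multiplication by a fixed cutoff function equal to $1$ on $\Pi$, the $v_\tau$ are
bounded in $C^{m+1}(\R^n)^r$. We apply Theorem \ref{finiteness}, after rescaling, to the
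affine spaces $\Gamma(x)=\{\xi: B(x)\xi=u(x)\}$. For every finite $X\subset\Pi$ we get a solution
of $Bv=u$ on $X$, with a $C^{m+1}$ bound independent of $X$. Let $X$ increase to a dense
subset of $\Pi$. The Arzel\`a--Ascoli theorem gives the required $v$.
\end{proof}

\paragraph{From finite class to class $C^\infty$.}
Recall Whitney's spectral theorem \cite[Chapter II]{Malgrange}. For
$0\leqslant m\leqslant\infty$, an element of $C^m(\Omega)^r$ lies in the closure of a
submodule if and only if, at each point, its $m$-jet is the $m$-jet of an element of
that submodule. Set
\[
Z_m=\{z\in C^m(\Omega)^r: Bz=0\}.
\]

\begin{lemm}\label{density}
For all integers $m'\geqslant m$, the space $Z_{m+d}$ is contained in the closure of $Z_{m'}$
in $C^m(\Omega)^r$.
\end{lemm}

\begin{proof}
This closure is a $C^m(\Omega)$-module. So it suffices, given $z\in Z_{m+d}$ and
$x\in\Omega$, to find an element of $Z_{m'}$ with the same $m$-jet as $z$ at $x$.

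Let $\zeta$ be the Taylor polynomial of $z$ at $x$ of degree $m+d$, so that
$\hat B_x\zeta\in\n^{m+d+1}$. Let $(s,t)$ be a homotopy with loss $d$ at $x$. Since
$\hat B_xs\hat B_x=\hat B_x$, the series $\zeta-s\hat B_x\zeta$ lies in $\ker\hat B_x$, and it is
congruent to $\zeta$ modulo $\n^{m+1}$. By Borel's theorem it is the Taylor series at $x$ of a
smooth map $g$. Then $Bg$ is flat at $x$, hence
\[
Bg=\rho\,u',\qquad \rho(x')=|x'-x|^{2m+2},
\]
where $u'$ is smooth near $\Pi$ and $Au'=0$. By Lemma \ref{finiteclass}, $u'=Bv'$ on $\Pi$ with $v'$
of class $C^{m'}$. The map $g-\rho v'$ belongs to $Z_{m'}$ and has the required jet.
\end{proof}

We conclude by the Mittag-Leffler procedure. Let $(\Omega_j)$ be an exhaustion of $\Omega$ by
relatively compact open sets. We construct solutions $v_j\in C^{j+d}(\Omega)^r$ of $Bv_j=u$,
starting from any $v_0$. Given $v_j$, choose a solution $v'$ of class $C^{j+1+d}$. Then
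$v_j-v'\in Z_{j+d}$. By Lemma \ref{density} there is $z\in Z_{j+1+d}$ such that $v_{j+1}=v'+z$
satisfies
\[
\|v_{j+1}-v_j\|_{C^j(\Omega_j)}\leqslant2^{-j}.
\]
For every $m$, the sequence $(v_j)_{j\geqslant m}$ converges in $C^m(\Omega)^r$. Its limit is a
smooth solution of $Bv=u$, and Theorem \ref{mainthm} follows. \qed

\section{Formal complexes in families.}\label{sectionfamilies}

In this section we prove Proposition \ref{families}. Exactness persists, with the same
loss, as long as finitely many values of the Hilbert--Samuel function of the cokernel of
$A$ do not change. The difficulty is to go through the scales at which they drop. We
encode these scales by the prime ideals of a valuation ring.

\subsection{Standard bases over a local ring.}

Let $W$ be a local ring with residue field $\kappa$. A bar denotes reduction to $\kappa$.

\paragraph{Finite free complexes.}
Let $L_2\xrightarrow{b}L_1\xrightarrow{a}L_0$ be a complex of finite free $W$-modules whose
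reduction is exact. Then there are linear maps $s_0,t_0$ such that
\begin{equation}\label{split}
bs_0+t_0a=\Id,\qquad s_0t_0=0 .
\end{equation}
Indeed, choose vectors of $L_2$ whose images reduce to a basis of $\im\bar b$. Their span
is mapped isomorphically by $b$ onto a direct summand $L_1'$ of $L_1$. Let $L_1''$ be a
complement. The map $a$ vanishes on $L_1'$ and $\bar a$ is injective on $\bar L_1''$, so
$a|_{L_1''}$ has a left inverse $t_0:L_0\to L_1''$. We take for $s_0$ the projection onto $L_1'$
followed by the inverse of $b$.

\paragraph{Models.}
Give a weight in $\mathbb N$ to each basis vector $e$ of a finite free $R_W$-module, and
define the degree of $y^\alpha e$ to be $|\alpha|$ plus the weight of $e$. Let $F^j$ be the set of
vectors whose terms have degree $\geqslant j$. A matrix is \emph{filtered} if it preserves
every $F^j$. Its \emph{leading part}, denoted by a subscript $0$, is then the part which
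preserves the degree.

\begin{defi}
A model of a complex $(A,B)$ over $W$ consists of two matrices $P,Q$ over $R_W$ and of weights
such that
\[
A'=\begin{pmatrix}A&AP\end{pmatrix},\qquad
B'=GQ,\qquad\text{where } G=\begin{pmatrix}B&-P\\0&\Id\end{pmatrix},
\]
are filtered, and such that the reduction of $(A'_0,B'_0)$ is exact in every degree. We
require the basis of $R_W^p$ and the first $q$ basis vectors of the source of $A'$ to have
weight $0$. The height of the model is its largest weight.
\end{defi}

Note that $A'G=0$ for every choice of $P$.

\begin{lemm}\label{models}
Let $(A,B)$ be a complex over $W$.
\begin{enumerate}
\item If it has a model of height $d$, it has a homotopy with loss $d$.
\item If $W$ is a field and the complex is exact, it has a model.
\item Assume that $(\bar A,\bar B)$ has a model of height $d$, and that for every
$j\leqslant d$ the cokernel of $A$ modulo $\n^j$ is a free $W$-module. Then $(A,B)$ has a
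model of height $d$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Apply (\ref{split}) to $(A_0',B_0')$ in each degree. This defines maps $s_0,t_0$ which
preserve the degree, and $\nu=\Id-B's_0-t_0A'$ sends $F^j$ into $F^{j+1}$. The identities
$A'B'=0$ and $s_0t_0=0$ show that $\nu$ commutes with $B's_0$. Hence
\[
s'=s_0\sum_{i\geqslant0}\nu^i,\qquad t'=\sum_{i\geqslant0}\nu^i\,t_0
\]
preserve the filtrations and satisfy $B's'+t'A'=\Id$. Let $\iota$ be the inclusion of the
first $q$ coordinates and let $\pi=(\Id\ \ P)$. Then $\pi\iota=\Id$, $A'\iota=A$ and
$\pi G=(B\ \ 0)$. Since $F^j\subset\n^{j-d}$, the maps $s=(\Id\ \ 0)Qs'\iota$ and $t=\pi t'$ form
a homotopy with loss $d$.

(2) The initial forms of the elements of $\im A$ span a graded submodule of $W[y]^p$.
Choose $P$ so that the initial forms of the columns of $AP$ generate it, and take the orders
of these columns as weights. By successive approximation,
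$A'F^j=\im A\cap\n^j$ for all $j$. Let $\xi\in\ker A_0'$ be homogeneous of degree $j$. Then
$A'\xi\in\im A\cap\n^{j+1}=A'F^{j+1}$, so $\xi$ is the leading term of an element of $\ker A'$.
Exactness of $(A,B)$ gives $\ker A'=\im G$. We can therefore choose $Q$ so that the leading
terms of the columns of $GQ$ are homogeneous generators of $\ker A_0'$, and take their
degrees as weights.

(3) A map of finite free $W$-modules with free cokernel has a kernel which commutes with
reduction. A column of $\bar P$ of weight $j$ lies in the kernel of $\bar A$ modulo $\n^j$. It
therefore lifts to a column whose image by $A$ lies in $\n^j$. This defines $P$, and $A'$ is
filtered.

We lift the columns of $\bar Q$ by increasing weight. Suppose that those of weight $<j$ have
been lifted so that the corresponding columns of $B'$ are filtered. Take any lift of a column
of weight $j$, and let $\beta$ be its image by $G$. Suppose that $\beta\in F^c$ with $c<j$, and let
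$\beta_c$ be its component of degree $c$. Then $A_0'\beta_c=0$ and $\bar\beta_c=0$. In degree $c$,
the complex $(A_0',B_0')$ only involves columns which are already lifted. So (\ref{split})
applies and gives $\beta_c=B_0's_0\beta_c$, where $s_0\beta_c$ reduces to $0$. Subtracting
$Qs_0\beta_c$ from our lift, we get another lift for which $\beta\in F^{c+1}$. After at most $j$
such corrections, $\beta\in F^j$.
\end{proof}

\subsection{Complexes over a valuation ring.}

For a matrix $A$ with $p$ rows over $R_\kappa$, where $\kappa$ is a field, let $h_A(j)$ be the
dimension of the cokernel of $A$ modulo $\n^j$. We order these Hilbert--Samuel functions
pointwise. The following fact is classical.

\begin{lemm}\label{dcc}
For fixed $n$ and $p$, and arbitrary fields, every decreasing sequence $h_1\geqslant h_2\geqslant\cdots$
of such functions is stationary.
\end{lemm}

\begin{proof}
Fix a monomial order which refines the degree. Then $h_i(j)$ is the number of monomial vectors
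of degree $<j$ outside the set $\mathcal N_i$ of lowest monomials of the $i$-th image. This set
is stable under multiplication by the variables. After passing to a subsequence, the
indicator functions of the $\mathcal N_i$ converge pointwise to that of a stable set $\mathcal N$,
whose counting function is $h=\inf h_i$. By Dickson's lemma $\mathcal N$ has finitely many
generators, so $\mathcal N\subset\mathcal N_i$ for large $i$. This gives $h_i\leqslant h$, hence $h_i=h$.
\end{proof}

\begin{prop}\label{valuation}
Let $V$ be a valuation ring and let $(A,B)$ be a complex over $V$ whose reduction is exact. Then
for every $m$ there is $l$ such that
\begin{equation}\label{approx}
u\in R_V^q,\quad Au\in\n^l\quad\Longrightarrow\quad u\in BR_V^r+\n^m .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{dcc} we may argue by induction on $h_{\bar A}$, for all valuation rings at once.

\textbf{Step 1}, we find the first scale at which the Hilbert--Samuel function drops. Choose a
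model of $(\bar A,\bar B)$, of height $d$. Over a valuation ring, every matrix is equivalent to a
diagonal one. Diagonalize the $V$-linear maps induced by $A$ modulo $\n^j$, for $j\leqslant d$. Let
$\varepsilon$ be one of the non invertible diagonal entries which divides all the others, and let
$\varepsilon=0$ if there is none. Over the local ring $V/\varepsilon V$ the cokernels of these
maps are free. By Lemma \ref{models}, the complex has a homotopy with loss $d$ over
$V/\varepsilon V$. If $\varepsilon=0$, this proves (\ref{approx}) with $l=m+d$.

Assume $\varepsilon\neq0$. The homotopy is determined by its values on monomial vectors. Lifting
these values without lowering their order, we get $V$-linear maps $s,t,\Theta$, which lower the
order by at most $d$, such that
\begin{equation}\label{almost}
Bs+tA=\Id-\varepsilon\Theta .
\end{equation}
The ring $V'=V[1/\varepsilon]$ is a valuation ring with maximal ideal
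$\mathfrak p=\bigcap_i\varepsilon^iV$. Let $\kappa'$ be its residue field. The rank of $A$ modulo
$\n^j$ over $\kappa'$ is the number of diagonal entries outside $\mathfrak p$. It is at least the rank
over the residue field of $V$ for every $j$, and it is larger for some $j$ because
$\varepsilon\notin\mathfrak p$. So the Hilbert--Samuel function over $\kappa'$ is
\textbf{strictly smaller} than $h_{\bar A}$.

\textbf{Step 2}, we show that the complex is exact over $\kappa'$. There is no prime ideal strictly
between $\mathfrak p$ and the radical of $\varepsilon V$. Hence $\kappa'$ carries a
non-archimedean absolute value which is at most $1$ on the image of $V$ and satisfies
$0<|\varepsilon|<1$. Let $K$ be a complete valued extension of $\kappa'$ containing an element
$\lambda$ with $\lambda^{d+1}=\varepsilon$. Consider the Tate algebra in the variables $y_i/\lambda$,
\[
T=\Big\{\sum c_\alpha y^\alpha: c_\alpha\in K,\ |c_\alpha||\lambda|^{|\alpha|}\to0\Big\},\qquad
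\Big\|\sum c_\alpha y^\alpha\Big\|=\max_\alpha|c_\alpha||\lambda|^{|\alpha|} .
\]
It contains the image of $R_V$, since $|\lambda|<1$. The maps $s,t,\Theta$ send $y^\alpha e$ to
vectors of norm at most $|\lambda|^{|\alpha|-d}$. So they induce $K$-linear operators of norm at
most $|\lambda|^{-d}$ between powers of $T$. The identity (\ref{almost}) holds for these
operators, since it holds on monomial vectors, and
$\|\varepsilon\Theta\|\leqslant|\lambda|<1$.

If $u\in T^q$ and $Au=0$, then $\varepsilon\Theta u=u-Bsu$ is again in the kernel of $A$. By iteration,
\[
u=Bs\sum_{i\geqslant0}(\varepsilon\Theta)^iu .
\]
Thus the complex is exact over the ring $T$. This ring is Noetherian \cite[5.2.6]{BGR}, so its
completion $K[[y]]$ at the origin is flat over it, and the complex is exact over $K$. Finally
$K[[y]]$ is faithfully flat over $\kappa'[[y]]$, hence the complex is exact over $\kappa'$.

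\textbf{Step 3}, we return to $V$. By the first two steps, the induction hypothesis applies to
$V'$. Given $m$, let $l'\geqslant m$ be such that (\ref{approx}) holds over $V'$ with $l'$ in place
of $l$. The kernel of $A$ modulo $\n^{l'}$ is a finitely generated $V$-module, as we see on a
diagonal form. Clearing denominators in finitely many congruences modulo $\n^m$, we find an
integer $k$ such that
\begin{equation}\label{denominators}
u\in R_V^q,\quad Au\in\n^{l'}\quad\Longrightarrow\quad\varepsilon^ku\in BR_V^r+\n^m .
\end{equation}
Now let $u\in R_V^q$ satisfy $Au\in\n^l$. By (\ref{almost}),
\[
u=Bsu+tAu+\varepsilon\Theta u,\qquad tAu\in\n^{l-d}.
\]
Applying $A$ and cancelling $\varepsilon$, we get $A\Theta u\in\n^{l-d}$. After $k$ iterations,
\[
u-\varepsilon^k\Theta^ku\in BR_V^r+\n^{l-kd},\qquad A\Theta^ku\in\n^{l-kd}.
\]
Take $l=l'+kd$ and apply (\ref{denominators}) to $\Theta^ku$. This proves (\ref{approx}).
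\end{proof}

\subsection{Proof of Proposition \ref{families}.}

\paragraph{The complex attached to a sequence of parameters.}
Fix a non principal ultrafilter on $\mathbb N$. The words ``for almost all $i$'' refer to it. Let
${}^*\R$ be the corresponding ultrapower of $\R$. The classes of bounded sequences form a valuation
ring $V$, with fraction field ${}^*\R$ and residue field $\R$.

A sequence $\tau_i\to\tau_0$ defines, coefficient by coefficient, a complex $(A,B)$ over $V$. Its
reduction is $(A_{\tau_0},B_{\tau_0})$, so Proposition \ref{valuation} applies to it. It follows that
$(A,B)$ is exact over ${}^*\R$. Indeed, if $u$ is a relation over ${}^*\R$, we may truncate $u$ at
order $l$, clear denominators and apply (\ref{approx}). Thus $u\in\im B+\n^m$ for every $m$, and
$u\in\im B$ by Krull's intersection theorem.

\paragraph{The first claim.}
If it fails, there is a sequence $\tau_i\to\tau_0$ such that $(A_{\tau_i},B_{\tau_i})$ has no homotopy
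with loss $i$. Choose a model of $(A,B)$ over the field ${}^*\R$, of height $d$. We may assume that $P$
and $Q$ are polynomial, since their terms of order $>d$ affect neither the filtration conditions nor
the leading parts. Represent them by sequences $P_i,Q_i$ of real polynomial matrices of bounded
degree, and form the matrices $A_i',B_i'$ from $A_{\tau_i},B_{\tau_i},P_i,Q_i$. To be filtered means
that finitely many coefficients vanish, so $A_i'$ and $B_i'$ are filtered for almost all $i$.

We claim that their leading parts form an exact complex for almost all $i$. Let $D\subset{}^*\R$ be
the subring generated by the finitely many coefficients of $A_0'$ and $B_0'$. The homology of
$(A_0',B_0')$ over $D[y]$ is finitely generated and vanishes after extension to ${}^*\R$. Hence it is
killed by some nonzero $e\in D$. By generic freeness \cite[Theorem 14.4]{Eisenbud}, we may also assume
that the cokernel of $A_0'$ becomes free over $D[1/e]$. The complex then remains exact after every base
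change $D[1/e]\to\R$. Since $D[1/e]$ is a finitely presented ring, the $i$-th terms of sequences
representing its generators define such a base change for almost all $i$. This proves our claim.

So $(A_{\tau_i},B_{\tau_i})$ has a model of height $d$ for almost all $i$. By Lemma \ref{models} it has a
homotopy with loss $d$, which is a contradiction when $i\geqslant d$.

\paragraph{The second claim.}
If it fails, there are $\tau_i\to\tau_0$ and $u_i\in\ker A_{\tau_i}$ such that the equation
$B_{\tau_i}(0)v=u_i(0)$ has no solution with $|v|\leqslant i|u_i|_i$. Then $u_i(0)\neq0$, and we normalize
$|u_i|_i=1$. The sequence $(u_i)$ defines $u\in R_V^q$ with $Au=0$. By (\ref{approx}) with $m=1$, there is
$v\in V^r$ such that $B(0)v=u(0)$. A bounded sequence $(v_i)$ representing $v$ satisfies
$B_{\tau_i}(0)v_i=u_i(0)$ for almost all $i$, which is a contradiction for large $i$. \qed

\section{Closed modules and division.}

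\subsection{The relations of a closed module.}

If $\im A$ is closed over $M$, then it is closed over every open subset. This follows from the spectral
theorem and a partition of unity. We work in an open set $U\subset\R^n$, and we recall a result of Tougeron
\cite[Proposition V.2.3]{Tougeron} together with its short proof.

\begin{lemm}\label{flat}
Let $A$ be a smooth matrix with closed range on $U$, and let $X$ be closed in $U$. If $h\in\im A$ is flat on
$X$, then $h=Ag$ with $g$ flat on $X$. Moreover, for all $x\in U$, every element of $\ker\hat A_x$ is the
Taylor series of an element of $\ker A$.
\end{lemm}

\begin{proof}
By \cite[Lemme V.2.4]{Tougeron} we can write $h=\theta h'$, where the function $\theta$ and the vector $h'$
are smooth and flat on $X$, and $\theta>0$ outside $X$. At every point, the Taylor series of $h'$ lies in the
range of that of $A$. By the spectral theorem $h'=Ag'$, and we take $g=\theta g'$.

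Given an element of $\ker\hat A_x$, realize it by a smooth map $g_1$. Then $Ag_1$ is flat at $x$, so
$Ag_1=Ag_2$ with $g_2$ flat at $x$. The required relation is $g_1-g_2$.
\end{proof}

The existence of a resolution only needs the conclusion of this lemma at one point.

\begin{prop}\label{oka}
Let $A$ be a smooth matrix. Assume that every element of $\ker\hat A_x$ is the Taylor series of a germ of
relation at $x$. Then a resolution (\ref{resolution}) exists near $x$.
\end{prop}

\begin{proof}
Let the columns of $B_2$ be relations whose Taylor series generate $\ker\hat A_x$. By Theorem \ref{mainthm},
$\ker A=\im B_2$ near $x$. In particular $B_2$ has closed range near $x$, so by Lemma \ref{flat} it satisfies the
same hypothesis as $A$. We construct $B_3,B_4,\dots$ in the same way, shrinking the neighborhood each time. Set
$B_1=A$. By Hilbert's syzygy theorem, the formal relations of $B_{N-1}$ at $x$ form a free module. We choose
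$B_N$ to lift a basis of it. Theorem \ref{mainthm}, applied to the complex $(B_N,0)$, shows that $B_N$ is
injective on sections near $x$.
\end{proof}

\subsection{Proof of Theorem \ref{closedthm}.}

If $\sigma$ exists and $h_i\in\im A$ tends to $h$, then $(\sigma h_i)$ is a Cauchy sequence whose limit solves
$Au=h$. So $(2)$ implies $(1)$.

Assume that $\im A$ is closed. Lemma \ref{flat} and Proposition \ref{oka} give the local resolutions. If $M$ is
compact, take a finite family $(\chi_i)$ with $\sum\chi_i^2=1$, subordinated to their domains. The local generators
of $\ker A$, multiplied by $\chi_i$, generate $\ker A$ over $C^\infty(M)$. It remains to construct $\sigma$.

\paragraph{A right inverse on a cube.}
Let $\mathbf s$ be the space of rapidly decreasing sequences. We use the theorem of Vogt and Wagner \cite{VW}, see also
\cite[Theorem 30.1]{MV}: an exact sequence $0\to Y'\to Y\to Y''\to0$ of nuclear Fr\'echet spaces splits if $Y'$ is
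isomorphic to a quotient of $\mathbf s$ and $Y''$ to a closed subspace of $\mathbf s$.

Let $U$ be a chart over which (\ref{resolution}) exists and all the bundles are trivial, and let $p,q,r$ be the ranks
of $E_0,E_1,E_2$. For a closed cube $\Pi\subset U$, let $\mathcal D(\Pi)$ be the space of smooth functions supported in
$\Pi$. It is isomorphic to the Schwartz space of $\R^n$, hence to $\mathbf s$, and so are its nonzero finite powers. We
apply Lemma \ref{flat} to $A$ and to $B_2$, taking for $X$ the complement of the interior of $\Pi$. This gives
\[
A\,\mathcal D(\Pi)^q=\im A\cap\mathcal D(\Pi)^p,\qquad
B_2\,\mathcal D(\Pi)^r=\ker A\cap\mathcal D(\Pi)^q .
\]
Hence we have an exact sequence of nuclear Fr\'echet spaces
\[
0\longrightarrow B_2\,\mathcal D(\Pi)^r\longrightarrow\mathcal D(\Pi)^q
\xrightarrow{A}\im A\cap\mathcal D(\Pi)^p\longrightarrow0 .
\]
Its first term is a quotient of $\mathbf s$ by the open mapping theorem, and its last term is a closed subspace of
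$\mathbf s$. So $A$ has a continuous linear right inverse $\sigma_\Pi$ on $\im A\cap\mathcal D(\Pi)^p$, with values in
$\mathcal D(\Pi)^q$.

\paragraph{Gluing.}
Choose a locally finite family of such cubes $\Pi_i$ whose interiors cover $M$, and a subordinated partition of unity
$(\varphi_i)$. If $h\in\im A$, then $\varphi_ih\in\im A$ is supported in $\Pi_i$. The locally finite sum
\[
\sigma h=\sum_i\sigma_{\Pi_i}(\varphi_ih)
\]
defines a continuous linear map, and $A\sigma h=h$. \qed

\paragraph{Division of distributions.}
By duality, a system with closed range has locally finitely many compatibility conditions.

\begin{coro}
Assume that $\im A$ is closed, and let $U$ be a chart as above. For $\mu\in\mathcal D'(U)^q$, the system ${}^tA\eta=\mu$ has
a solution $\eta\in\mathcal D'(U)^p$ if and only if ${}^tB_2\,\mu=0$.
\end{coro}

\begin{proof}
The condition is necessary since $AB_2=0$. Assume that it holds, and first that $\mu$ has compact support. Then $\mu$ is a
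continuous linear form on $C^\infty(U)^q$ which vanishes on $\im B_2=\ker A$. By the open mapping theorem it factors through
a continuous form on $\im A$, and we extend this form to $\eta$ by the Hahn--Banach theorem. We may multiply $\eta$ by any cutoff
function equal to $1$ near the support of $\mu$. The general case then follows by a partition of unity.
\end{proof}

\section{Applications to rings of germs.}

We denote by $\mathcal O_n$, $\mathcal E_n$ and $\mathcal F_n$ the rings of analytic germs, of smooth germs and of formal power
series at the origin of $\R^n$.

\paragraph{Flatness along a smooth map.}
A smooth germ $f:(\R^n,0)\to(\R^k,0)$ makes $\mathcal E_n$ and $\mathcal F_n$ into $\mathcal O_k$-modules. The following statement
requires no general position of $f$. When $f$ is the identity, it is the flatness theorem of Malgrange.

\begin{coro}
Let $L$ be a finitely generated $\mathcal O_k$-module and let $i\geqslant1$. Then
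\[
\operatorname{Tor}_i^{\mathcal O_k}(L,\mathcal F_n)=0\quad\Longrightarrow\quad
\operatorname{Tor}_i^{\mathcal O_k}(L,\mathcal E_n)=0 .
\]
In particular, if $\mathcal F_n$ is flat over $\mathcal O_k$, so is $\mathcal E_n$.
\end{coro}

\begin{proof}
Take a resolution of $L$ by finite free modules and compose its matrices with $f$. Apply Theorem \ref{mainthm} in degree $i$.
\end{proof}

\paragraph{Regular sequences and the division of forms.}

\begin{coro}
\begin{enumerate}
\item Let $f_1,\dots,f_c\in\mathcal E_n$ have Taylor series which form a regular sequence in $\mathcal F_n$. Then their Koszul complex
over $\mathcal E_n$ is exact in positive degrees, and they form a regular sequence in $\mathcal E_n$.
\item Let $\omega_1,\dots,\omega_c$ be germs of smooth $1$-forms and let $\omega=\omega_1\wedge\dots\wedge\omega_c$. Assume that the Taylor
series of the coefficients of $\omega$ generate an ideal of height $>j$ in $\mathcal F_n$. Then every germ of smooth $j$-form $\eta$ with
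$\omega\wedge\eta=0$ can be written $\eta=\sum_i\omega_i\wedge\gamma_i$ with smooth $\gamma_i$.
\end{enumerate}
\end{coro}

\begin{proof}
(1) The Koszul complex is formally exact in positive degrees, so Theorem \ref{mainthm} applies. The same holds for $f_1,\dots,f_i$, for
each $i\leqslant c$. Exactness in degree one shows that $f_i$ is not a zero divisor modulo $(f_1,\dots,f_{i-1})$.

(2) The maps $B(\gamma_1,\dots,\gamma_c)=\sum\omega_i\wedge\gamma_i$ and $A\eta=\omega\wedge\eta$ form a complex. By Saito's theorem
\cite{Saito}, such a complex is exact over a Noetherian ring when $j$ is less than the depth of the ideal of coefficients of $\omega$. In
$\mathcal F_n$ the depth of an ideal equals its height. We conclude by Theorem \ref{mainthm}.
\end{proof}

\paragraph{A criterion for closedness without inequalities.}

\begin{coro}
Let $B$ be a matrix over $\mathcal E_n$ and let $c$ be the rank of $\hat B_0$ over the fraction field of $\mathcal F_n$. Assume that the minors
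of $B$ of size $c+1$ vanish identically and that the cokernel of $\hat B_0$ is torsion free. Then $B$ has closed range on every small enough
open neighborhood of $0$.
\end{coro}

\begin{proof}
Let $b_1,\dots,b_r$ be the columns of $B$, and set
\[
Au=(u\wedge b_{i_1}\wedge\dots\wedge b_{i_c})_{i_1<\dots<i_c}.
\]
The hypothesis on the minors means that $AB=0$. An element of $\ker\hat A_0$ lies in the span of the columns of $\hat B_0$ over the fraction field.
It therefore lies in $\im\hat B_0$, because the cokernel is torsion free. By Theorem \ref{mainthm}, $\im B=\ker A$ near $0$, and this module is closed.
\end{proof}

\end{document}
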